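\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\CW}{\widetilde{\mathrm{CH}}{}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\KMW}{K^{\mathrm{MW}}}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ext}{Ext}
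\DeclareMathOperator{\ord}{ord}

\title[Euler class groups of regular rings]{On the Euler class groups and Chow--Witt groups of regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Euler class group of a regular noetherian domain of dimension $d\geq 3$ is its Chow--Witt group of cycles of codimension $d$, and that the weak Euler class group is the corresponding Chow group. No base field is needed, and the residue fields are arbitrary. It follows that a projective module of rank $d$ has a free summand of rank one exactly when its Chow--Witt Euler class vanishes. For rings of finite type over $\Z$, the vanishing of the top Chern class is enough.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be a regular noetherian domain of dimension $d$ and let $L$ be an invertible $A$-module. An \emph{orientation} of an ideal $J$ of height $d$ is a surjection $(L\oplus A^{d-1})\otimes A/J\to J/J^2$, taken up to automorphisms of the source of determinant $1$. It is \emph{global} if it comes from a surjection $L\oplus A^{d-1}\to J$. The Euler class group $E(A,L)$ of Nori and Bhatwadekar--Sridharan \cite{BS00} is generated by the oriented primary ideals of height $d$, with the relation that the primary components of a globally oriented ideal add up to zero.

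Barge and Morel \cite{BM} introduced a more computable group, the Chow--Witt group $\CW^d(A,L)$. It is generated by symmetric bilinear forms over the residue fields at points of codimension $d$, modulo residues along curves. Taking local degrees defines a homomorphism
\[
\deg\colon E(A,L)\to \CW^d(A,L),
\]
and their comparison problem is to decide whether it is bijective. For $L$ trivial, Asok and Fasel proved that it is when $A$ is smooth over an infinite field of characteristic $\neq 2$ \cite{AF}, and Asok removed the restriction on the characteristic \cite{Asok}; see also \cite{Das}. To our knowledge the problem has remained open over finite fields and in mixed characteristic. We solve it for all regular rings:

\begin{thm}\label{thm:main}
Let $A$ be a regular noetherian domain of dimension $d\geq 3$ and let $L$ be an invertible $A$-module. Then $\deg\colon E(A,L)\to\CW^d(A,L)$ is an isomorphism.
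\end{thm}

In particular, $A$ may be ramified or non-excellent, and $2$ need not be invertible. The definition of $\CW^d(A,L)$ in this generality is recalled in Section~\ref{sec:degree}. There we also attach to every projective module $P$ of rank $d$ its Euler class $e(P)\in\CW^d(A,\det P)$, the sum of the local degrees of a general linear form on $P$.

\begin{thm}\label{thm:split}
Let $A$ be a regular noetherian domain of dimension $d\geq 3$.
\begin{enumerate}
\item A projective $A$-module $P$ of rank $d$ has a free direct summand of rank one if and only if $e(P)=0$.
\item An orientation of an ideal of height $d$ is global if and only if its degree in $\CW^d(A,L)$ is zero.
\end{enumerate}
\end{thm}

For smooth affine varieties, (1) was conjectured in \cite{BM} and proved over perfect fields by Morel \cite{Morel}; see \cite{FS} for dimension $3$. For noetherian rings with infinite residue fields, Schlichting has a splitting criterion in terms of a sheaf cohomology group, which agrees with the Chow--Witt group for smooth schemes over an infinite perfect field \cite[Theorem 6.18 and Remark 6.19]{Schlichting}.

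There is an unoriented version of Theorem~\ref{thm:main}. The \emph{weak Euler class group} $E_0(A)$ is obtained from $E(A,A)$ by identifying all orientations of each primary ideal. Bhatwadekar and Sridharan asked whether it is the Chow group of zero-cycles when $A$ is smooth over a field \cite[Remark 3.13]{BS99}. For infinite fields this was proved in \cite{AF,Asok}.

\begin{thm}\label{thm:weak}
Let $A$ be a regular noetherian domain of dimension $d\geq 3$. Then the cycle map $E_0(A)\to\CH^d(A)$ is an isomorphism. If $A$ is smooth over a finite field, the group of zero-cycles rationally equivalent to zero is generated by the reduced complete intersections.
\end{thm}

\begin{rem}
Our proofs also work for $d=2$, provided that $L$ and $\det P$ are trivial.
\end{rem}

Over the integers the orientations turn out to be irrelevant. This gives an arithmetic counterpart of Murthy's splitting theorem over algebraically closed fields \cite{Murthy}:

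\begin{cor}\label{cor:arith}
Let $A$ be a regular domain of dimension $d\geq 3$, finitely generated over $\Z$. A projective module $P$ of rank $d$ has a free direct summand of rank one if and only if $c_d(P)=0$ in $\CH^d(A)$. A local complete intersection ideal of height $d$ is generated by $d$ elements if and only if its cycle is rationally equivalent to zero.
\end{cor}

The proof in \cite{AF} rests on motivic homotopy theory and on the homotopy invariance of Euler class groups. We use neither. By adding residual points, we show that the classes in $E(A,L)$ supported at one point satisfy four identities, similar to those of van der Kallen's weak Mennicke symbols \cite{vdK}. We then prove that, on a regular local ring, every function satisfying these identities factors through the local degree (Corollary~\ref{cor:local}). As in Kato's proof of Bloch's formula for zero-cycles \cite{Kato}, the local classes are described inductively by functions on curves. The main step is to move an arbitrary curve into a regular hypersurface. We do this on a regular surface that is finite over the local ring but need not be embedded in it.

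\section{A general position lemma}\label{sec:position}

We often use prime avoidance in the following form: if an ideal $J$ is contained in none of finitely many primes, then every coset of $J$ has an element outside all of them. Here is a variant for polynomial conditions.

\begin{lem}\label{lem:avoid}
Let $\fq_1,\dots,\fq_r$ be nonmaximal primes of a ring $A$, let $J$ be an ideal contained in none of them, and let $\Phi_i\in k(\fq_i)[t_1,\dots,t_m]$ be nonzero polynomials. Then there is $z\in J^m$ with $\Phi_i(z)\neq 0$ for all $i$.
\end{lem}

\begin{proof}
For each $i$, multiply $J$ by a maximal ideal containing $\fq_i$. Choose $t$ in the resulting ideal and outside every $\fq_i$. Then $t$ is a nonzero nonunit in $A/\fq_i$, so its positive powers are distinct there. Choose the coordinates of $z$ among these powers, one at a time.
\end{proof}

In particular, let $Y$ be a noetherian $A$-scheme and $t$ a function on $Y$. There is $z\in J$ such that $t-z$ is nonzero at each generic point of $Y$ lying over a nonmaximal prime that does not contain $J$. Indeed, such a point excludes at most one residue class of $z$. We refer to the passage from $Y$ to $\{t=z\}$ as \emph{slicing}.

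A \emph{curve} of a local ring $R$ is a prime $\fp$ with $\dim R/\fp=1$. Its residue field is infinite.

\begin{prop}\label{prop:surface}
Let $(R,\fm)$ be a complete regular local ring of dimension $d\geq 3$ and let $\fp$ be a curve. There is a regular local ring $B$ of dimension $2$, finite over $R$, such that:
\begin{enumerate}
\item the normalization of $R/\fp$ is $B/sB$ for some $s\in\fm_B\setminus\fm_B^2$;
\item $\fm B\not\subset\fm_B^2$;
\item $\dim_{k(\fr)}B\otimes_R k(\fr)\leq 2$ for every prime $\fr\neq\fm$, and this dimension is $1$ for $\fr=\fp$.
\end{enumerate}
\end{prop}

\begin{proof}
The normalization is a discrete valuation ring, finite over $R$. Write it as $R[u_1,\dots,u_n]/I$, let $\fM$ be the maximal ideal containing $I$, and put $T=R[u]_\fM$ and $r=n+d-2$. The ring $T$ is regular of dimension $r+2$, and $IT$ is generated by $r+1$ regular parameters. Fix $x\in\fm\setminus\fm^2$. Since $T/\fm T$ is regular of dimension $n$, we have $x\notin\fM^2T$.

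Choose $g_1,\dots,g_r\in I$ successively, with $g_i$ outside the ideal $(\fM^2,x,g_1,\dots,g_{i-1})T$ and outside the nonmaximal minimal primes of $(\fm,g_1,\dots,g_{i-1})T$. None of these ideals contains $I$, and at most one is not prime, so this is possible. Then $B=T/(g_1,\dots,g_r)$ is regular of dimension $2$ and satisfies (1) and (2). As $r\geq n$, the ring $B/\fm B$ is artinian. Since $R$ is henselian, $B$ is finite over $R$ and is a direct factor of $R[u]/(g_1,\dots,g_r)$. All this remains true if we change the $g_i$ by elements of $\fm I$.

Let $h_1,\dots,h_N$ be the products of a set of generators of $I$ with the monomials of degree $\leq 2$. Consider the equations $g_i+\sum_j t_{ij}h_j=0$ over the affine space $\A^{rN}_U$, where $U$ is the punctured spectrum of $R$. We form two incidence schemes.

The first lies over $U\setminus\{\fp\}$. It parametrizes pairs $(t,Y)$, where $Y\subset\A^n$ is a subscheme of length $3$ on which the equations hold. The Hilbert scheme of three points in $\A^n$ is smooth of relative dimension $3n$. The $h_j$ span $\mathcal O_Y$, since $I$ is the unit ideal here and polynomials of degree $\leq 2$ span $\mathcal O_Y$. So this incidence scheme has dimension at most
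\[
(d-1)+3n+rN-3r=rN+5-2d<rN.
\]
The second lies over $k(\fp)$, where $I$ defines a rational point of $\A^n$. It parametrizes pairs $(t,Y)$, where $Y$ has length $2$, contains that point, and satisfies the equations. The subschemes of length $2$ through a point form a family of dimension $n$, and each imposes $r$ independent conditions. So this scheme has dimension at most $n+rN-r<rN$.

Slice the disjoint union of the two incidence schemes by the $rN$ functions $t_{ij}$ in turn, with $J=\fm$. The dimension drops at each step, so the last slice is empty. The resulting values $t_{ij}\in\fm$ give (3).
\end{proof}

\section{Local degrees and residues}\label{sec:degree}

Let $F$ be a field of any characteristic. We use the Milnor--Witt ring $\KMW_*(F)$ of \cite[\S3.1]{Morel}, in which
\[
[fg]=[f]+\qf f[g],\quad [f][1-f]=[f][-f]=0,\quad \qf{-f}[f]=[f],\quad [f][g]=\epsilon[g][f],
\]
where $\epsilon=-\qf{-1}$. In degree zero it is $\GW(F)=\Z\times_{\Z/2}W(F)$. This group is generated by the $\qf u$, subject to the relations
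\begin{equation}\label{eq:GW}
\qf{uv^2}=\qf u,\quad \qf u+\qf{-u}=\qf1+\qf{-1},\quad \qf u+\qf v=\qf{u+v}+\qf{uv(u+v)},
\end{equation}
the last one for $u+v\neq0$ \cite[Lemmas 3.9 and 3.10]{Morel}. Let $I(F)$ be the ideal of elements of rank zero.

\begin{lem}\label{lem:K1}
The group $\KMW_1(F)$ is generated by the $[g]$ for $g\in F^\times$, subject to the relations
\[
[gh^2]=[g]+[h^2],\quad [h]+[-h]=[h^2]+[-1],\quad [g]+[h]+[e^2]=[e]+[ghe],
\]
where $e=g+h\neq0$. The map $[g]\mapsto(g,\qf g-1)$ identifies it with $F^\times\times_{I(F)/I(F)^2}I(F)$.
\end{lem}

\begin{proof}
The $[g]$ generate by \cite[Lemma 3.6]{Morel}. The first two relations follow from the formulas above. The third follows on multiplying $[g/e]+[h/e]=[gh/e^2]$ by $\qf e$. So the group $G$ with this presentation surjects onto $\KMW_1(F)$. By \eqref{eq:GW}, the homomorphism $F^{\times2}\to G$, $h^2\mapsto[h^2]$, has cokernel $\GW(F)/\Z\simeq I(F)$. The fiber product is an extension of $I(F)$ by $F^{\times 2}$, so $G$ maps isomorphically to it.
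\end{proof}

Let $A$ be a regular ring. For a prime $\fp$ of height $n$, let $H_\fp=H^n_{\fp}(A_\fp)$ and let $\omega_\fp$ be its socle, a line over $k(\fp)$. Write $\GW(\fp)$ for the Grothendieck--Witt group of $\omega_\fp$-valued symmetric forms over $k(\fp)$. It is a free $\GW(k(\fp))$-module of rank one, and each nonzero element of $\omega_\fp$ gives a basis. Put
\[
\KMW_1(\fp)=\KMW_1(k(\fp))\otimes_{\GW(k(\fp))}\GW(\fp).
\]
A \emph{form at $\fp$} is an $A_\fp$-module of finite length with a nondegenerate symmetric bilinear form with values in $H_\fp$. Reduction by a maximal totally isotropic submodule identifies the Witt group of such forms with that of the $\omega_\fp$-valued forms over $k(\fp)$ \cite[\S6]{QSS}. The length and the Witt class of a form at $\fp$ therefore define an element of $\GW(\fp)$.

Let $(R,\fm)$ be regular local of dimension $d$. A \emph{system} is a sequence $\bc$ of $d$ elements such that $R/(\bc)$ has finite length. A \emph{partial system} is a sequence $\ba$ of $d-1$ elements with $\dim R/(\ba)\leq1$. In both cases the unit ideal is allowed. A system is \emph{regular} if it generates $\fm$. The \emph{degree} $\deg(\bc)\in\GW(\fm)$ is the class of the form on $R/(\bc)$ that sends $(x,y)$ to the generalized fraction $\{xy/\bc\}\in H_\fm$. If $\Phi\in\mathrm{GL}_d(R)$, then $\deg(\Phi\bc)=\qf{\det\Phi}\deg(\bc)$. We write $\deg_\fp$ for the degree in $R_\fp$.

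The $H_\fp$ form the Cousin complex, an injective resolution of $R$. We normalize the sign of its differential $\delta$ so that $\delta\{xg^{-1}/\ba\}=\{x/(\ba,g)\}$. Let $(V,b)$ be a finite sum of forms at curves of $R$. A \emph{lattice} is a finitely generated $R$-submodule $\Lambda\subset V$ with the same localizations as $V$ at all curves. Put
\[
\Lambda^\#=\{v\in V\mid \delta b(v,\Lambda)=0\}\simeq\Ext_R^{d-1}(\Lambda,R).
\]
Lattices are Cohen--Macaulay of dimension one, and $\Ext^{d-1}_R(-,R)$ is an exact duality on such modules. So the usual construction of residues \cite[Chapter IV]{MH} applies. If $\Lambda\subset\Lambda^\#$, then $\delta b$ is a form at $\fm$ on $\Lambda^\#/\Lambda$. Enlarging $\Lambda$ amounts to reducing this form by a totally isotropic submodule, so its Witt class is independent of $\Lambda$. If $V_0\subset V$ is a Lagrangian, the image of $V_0\cap\Lambda^\#$ is again a Lagrangian. We obtain a homomorphism of Witt groups. Scaling a form of rank one over $k(\fp)$ by $g$ changes the index of $\Lambda$ in $\Lambda^\#$ by $\ord_{R/\fp}(g)$. Hence, by Lemma~\ref{lem:K1}, the order and the Witt residue combine to a homomorphism
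\[
\partial\colon\KMW_1(\fp)\to\GW(\fm).
\]
If the normalization of $R/\fp$ is finite, one can use lattices over it, and this gives the familiar description of $\partial$ by residues and transfers.

\begin{lem}\label{lem:degree}
If $\ba$ is a partial system and $(\ba,g)$ is a system, then
\[
\deg(\ba,g)=\sum_{\fp}\partial\big([g]\deg_\fp(\ba)\big),
\]
where $\fp$ ranges over the curves containing $\ba$.
\end{lem}

\begin{proof}
On ranks, this is the usual formula for the length of $R/(\ba,g)$. The lattice $\Lambda=R/(\ba)$ is self-dual for $b(x,y)=\{xy/\ba\}$, so $b$ has zero Witt residue. Its dual for $gb$ is $g^{-1}\Lambda$, and the form on $g^{-1}\Lambda/\Lambda$ is the one defining $\deg(\ba,g)$.
\end{proof}

Let now $A$ be a regular domain of dimension $d$. Replacing $H_\fp$ by $H_\fp\otimes L$ gives groups $\GW(\fp,L)$ and $\KMW_1(\fp,L)$. Following \cite{BM,Fasel}, we set
\[
\CW^d(A,L)=\operatorname{coker}\Big(\partial\colon\bigoplus_{\operatorname{ht}\fp=d-1}\KMW_1(\fp,L)\to\bigoplus_{\operatorname{ht}y=d}\GW(y,L)\Big).
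\]
Its quotient by the elements of rank zero in the groups $\GW(y,L)$ is $\CH^d(A)$.

Let $P$ be projective of rank $d$ and let $\alpha\colon P\to A$ vanish only at maximal ideals. If $y$ has height $d$ and $e_1,\dots,e_d$ is a basis of $P_y$, then
\[
\deg_y(\alpha)=\deg_y(\alpha e_1,\dots,\alpha e_d)\otimes(e_1\wedge\dots\wedge e_d)\in\GW(y,\det P)
\]
does not depend on the basis. By the Eisenbud--Evans theorem there is an $\alpha$ whose image has height $\geq d$; see \cite[Corollary 2.13]{BS00}.

\begin{prop}\label{prop:euler}
The class $e(P)=\sum_y\deg_y(\alpha)\in\CW^d(A,\det P)$ is independent of $\alpha$. In particular, it is zero if $P$ has a free direct summand of rank one.
\end{prop}

\begin{proof}
Let $\alpha$ and $\beta$ be two such linear forms. Suppose first that they have no common zero, and that they are linearly independent at all nonmaximal primes of height $<d-1$. Near a point where $\alpha\neq0$, choose a basis with $\alpha=(0,\dots,0,1)$ and write $\beta=(\bb,t)$. The forms are dependent exactly where $\bb$ vanishes. For a nonmaximal prime $\fp$ containing $\bb$, put
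\[
\xi_\fp(\alpha,\beta)=[t]\deg_\fp(\bb)\otimes(e_1\wedge\dots\wedge e_d).
\]
This does not depend on the basis. By Lemma~\ref{lem:degree}, the residue of $\sum_\fp\xi_\fp(\alpha,\beta)$ at $y$ is $\deg_y(\beta)$ whenever $\alpha(y)\neq0$. To exchange the roles of $\alpha$ and $\beta$ at $\fp$, use the basis $e_i-b_it^{-1}e_d$ (for $i<d$) and $t^{-1}e_d$. In this basis $\alpha=(-t^{-1}\bb,t^{-1})$. Since $[t^{-1}]=-\qf t[t]$, we get
\[
\xi_\fp(\beta,\alpha)=-\qf{-t}^{d-1}\xi_\fp(\alpha,\beta)=-\xi_\fp(\alpha,\beta).
\]
Thus $\sum_y(\deg_y\beta-\deg_y\alpha)$ is the boundary of $\sum_\fp\xi_\fp(\alpha,\beta)$.

Given $\alpha$ and $\alpha'$, it remains to find $\beta$ in this position with respect to both. Let $J$ be the product of the maximal ideals at which $\alpha$ or $\alpha'$ vanishes. Choose $\beta_0$ nonzero at these points, and generators $\gamma_j$ of $P^\vee$. Over the polynomial ring in variables $t_j$, the form $\beta=\beta_0+\sum t_j\gamma_j$ vanishes in codimension $d$. Apart from components lying over maximal ideals of $A$, both $\alpha\wedge\beta$ and $\alpha'\wedge\beta$ vanish in codimension $d-1$. Slicing preserves these lower bounds on the codimension, again apart from components over maximal ideals. Slicing by all the $t_j$ gives the required $\beta$.
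\end{proof}

Applying this to $P=L\oplus A^{d-1}$, we see that local degrees define the homomorphism $\deg\colon E(A,L)\to\CW^d(A,L)$ of the introduction.

\section{Symbols on regular local rings}\label{sec:symbols}

Let $(R,\fm)$ be a regular local ring of dimension $d\geq1$. Two systems are \emph{equivalent} if they generate the same ideal and differ by a matrix whose determinant is $1$ modulo that ideal. For example, $(\bb,f,g)$ is equivalent to $(\bb,-g,f)$. A \emph{symbol} on $R$ is a function $\sigma$ from equivalence classes of systems to an abelian group $M$, which vanishes on the unit ideal and satisfies
\begin{align}
\sigma(\ba,gh^2)&=\sigma(\ba,g)+\sigma(\ba,h^2),\tag{S1}\\
\sigma(\ba,h^2)&=\sigma(\ba,h)+\sigma(\ba,-h),\tag{S2}\\
\sigma(\ba,g)+\sigma(\ba,h)+\sigma(\ba,e^2)&=\sigma(\ba,e)+\sigma(\ba,ghe),\qquad e=g+h,\tag{S3}\\
\sigma(\bb,ff',g)+\sigma(\bb,f,f')+\sigma(\bb,f',f)&=\sigma(\bb,f,f'g)+\sigma(\bb,f',fg).\tag{S4}
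\end{align}
Each identity is required whenever all the sequences in it are systems, and (S4) is void if $d=1$.

Equivalence classes are open in the $\fm$-adic topology, and they are the same for $R$ and its completion. The variables in the identities can be approximated freely, so symbols on $R$ and on its completion are the same thing. If $d\geq2$ and $x\in\fm\setminus\fm^2$, then $\sigma(x,-)$ is a symbol on $R/xR$.

\begin{ex}\label{ex:degree}
The degree is a symbol. If $\ba$ is a partial system, (S1)--(S3) follow from Lemmas~\ref{lem:K1} and~\ref{lem:degree} and from $\deg(\ba,-1)=0$. If $(\bb,ff')$ is a partial system, (S4) follows from Lemma~\ref{lem:degree}: at a curve $\fp$ containing $(\bb,f)$ we have $\deg_\fp(\bb,ff')=\qf{f'}\deg_\fp(\bb,f)$ and $\qf{f'}[g]=[f'g]-[f']$, and similarly with $f$ and $f'$ exchanged. In the remaining cases all terms are zero.
\end{ex}

\begin{thm}\label{thm:local}
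A symbol on a regular local ring that vanishes on all regular systems is zero.
\end{thm}

The proof is by induction on $d$ and occupies the rest of this section.

\begin{lem}
Theorem~\ref{thm:local} holds for $d\leq2$.
\end{lem}

\begin{proof}
Fix $x\in\fm\setminus\fm^2$. If $d=1$, (S1) and (S2) give $\sigma(gx^2)=\sigma(g)$. This reduces us to units and uniformizers.

If $d=2$, we deduce that $\sigma$ vanishes on all systems with an entry $\pm x$. We show that $\sigma(f,g)=0$ by induction on the length $\ell(f,g)$ of $R/(f,g)$, which we may assume positive. One of $f$ and $g$ divides the other modulo $x$. After passing to an equivalent system, we thus have $f=xf'$.

If $g$ divides $f'$ modulo $x$, then $f\equiv x^2f''$ modulo $g$. By (S1) and (S2), $\sigma(f,g)=\sigma(f'',g)$, and the length has dropped. Otherwise $\ell(x,f')<\ell(x,g)$. Then (S4) gives $\sigma(xf',g)=\sigma(f',xg)$, and
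\[
\ell(f',xg)=\ell(f',x)+\ell(f',g)<\ell(x,g)+\ell(f',g)=\ell(f,g).\qedhere
\]
\end{proof}

From now on, let $d\geq3$, assume Theorem~\ref{thm:local} in dimension $d-1$, and let $\sigma$ be any symbol on $R$. We first decompose $\sigma$ into contributions of curves.

For a partial system $\ba$, let $Q(\ba)=\prod_\fp R_\fp/(\ba)$ be the total ring of fractions of $R/(\ba)$. By (S1), the formula
\[
\tau^\ba(g/h^2)=\sigma(\ba,g)-\sigma(\ba,h^2)
\]
defines a function on $Q(\ba)^\times$. Clearing denominators by squares shows that it satisfies (S1)--(S3). Let $\tau^\ba_\fp$ be its restriction to the factor $(R_\fp/(\ba))^\times$, the other coordinates being $1$.

\begin{lem}\label{lem:additive}
We have $\tau^\ba(g)=\sum_\fp\tau^\ba_\fp(g_\fp)$, and each $\tau^\ba_\fp$ satisfies the relations of Lemma~\ref{lem:K1}.
\end{lem}

\begin{proof}
Write $\tau=\tau^\ba$ and let $Q(\ba)=Q_1\times Q_2$ be a decomposition. The units $(u,v)$ and $(u',v')$ have the same sum and product as $(u,v')$ and $(u',v)$. If the sum is a unit, (S3) gives
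\[
\tau(u,v)-\tau(u',v)-\tau(u,v')+\tau(u',v')=0.
\]
The residue fields are infinite, so we can remove the condition on the sum by inserting a general $u''$ between $u$ and $u'$ and a general $v''$ between $v$ and $v'$. Since $\tau(1)=0$, this proves the first claim.

It follows that the failure of each of (S1)--(S3) for $\tau_\fp$ is a constant, independent of $g$ and $h$. For (S1) it is zero and for (S2) it is $\tau_\fp(-1)$, as we see by taking $g=h=1$. For (S3) it is zero, as we see by taking $g=v^2$ and $h=1-v^2$.
\end{proof}

For $w,g\in R_\fp^\times$, put $\tau^\ba_\fp(w;g)=\tau^\ba_\fp(wg)-\tau^\ba_\fp(w)$. This is unchanged if $w$ is multiplied by a square.

\begin{lem}\label{lem:change}
Let $\ba$ and $\ba'$ be partial systems contained in a curve $\fp$, with $\ba'=\Phi\ba$ for some $\Phi\in\mathrm{GL}_{d-1}(R_\fp)$. Then $\tau^{\ba'}_\fp(w;g)=\tau^\ba_\fp(w\det\Phi;g)$.
\end{lem}

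\begin{proof}
This is clear if $\Phi\in\mathrm{SL}_{d-1}(R)$. We proceed in three steps.

Suppose first that $\ba=(\bb,f)$ and $\ba'=(\bb,uf)$, where $(\bb,f,u)$ is a system. By (S4),
\[
\tau^{(\bb,uf)}(g)=\tau^{(\bb,f)}(ug)-\tau^{(\bb,f)}(u)+\tau^{(\bb,u)}(fg)-\tau^{(\bb,u)}(f)
\]
for every nonzerodivisor $g$ of $R/(\ba')$. By (S1), this extends to $g\in Q(\ba')^\times$. Taking $g$ equal to $1$ away from $\fp$ gives $\tau_\fp^{\ba'}(g)=\tau_\fp^\ba(ug)-\tau_\fp^\ba(u)$, which implies the claim.

Suppose next that $\ba=(\bb,f)$ and $\ba'=(\bb,f')$, and that $\fp$ is the only curve containing both. Let $T$ be the semilocalization of $R/(\bb)$ at the curves containing $ff'$. By the Chinese remainder theorem, there is $u\in T$ that is a unit at the curves containing $f$ and a unit multiple of $f'$ at the others. Then $v=uf/f'$ lies in $T$ and is a unit at the curves containing $f'$. Clearing denominators, we obtain $u,v\in R$ such that $uf\equiv vf'$ modulo $\bb$, and such that $(\bb,f,u)$ and $(\bb,f',v)$ are systems. Now apply the first step twice.

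In general, let $\fq=(\ba)R_\fp$. We choose $c_1,\dots,c_{d-1}\in R\cap\fq$ successively, and replace the entries of both $\ba$ and $\ba'$ by the $c_i$, one at a time. We ask that $c_i$ lie outside:
\begin{itemize}
\item the hyperplane of $\fq/\fp\fq$ spanned by $c_1,\dots,c_{i-1},a_{i+1},\dots,a_{d-1}$;
\item the minimal primes of $(c_1,\dots,c_{i-1},a_{i+1},\dots,a_{d-1})$;
\item the minimal primes of $(c_1,\dots,c_{i-1},a_i,\dots,a_{d-1})$ other than $\fp$.
\end{itemize}
We impose the same conditions with $\ba'$ in place of $\ba$. They can be met by avoiding the two hyperplanes and then changing $c_i$ by an element of a high power of $\fp$. Up to a signed permutation of determinant $1$, each replacement is covered by the second step.
\end{proof}

\begin{prop}\label{prop:theta}
There are homomorphisms $\theta_\fp\colon\KMW_1(\fp)\to M$, one for each curve $\fp$, such that
\begin{equation}\label{eq:theta}
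\sigma(\ba,g)=\sum_{\fp\supset\ba}\theta_\fp\big([g]\deg_\fp(\ba)\big)
\end{equation}
whenever $\ba$ is a partial system and $(\ba,g)$ is a system. If $\sigma$ vanishes on regular systems and $\fp\not\subset\fm^2$, then $\theta_\fp=0$.
\end{prop}

\begin{proof}
Fix $\fp$ and $g\in R_\fp^\times$. Let $\bc$ be a system of $R_\fp$ generating a proper ideal. By clearing denominators and changing the entries by elements of a high power of $\fp$, we can write $\bc=\Phi\ba$ with $\ba$ a partial system of $R$ and $\Phi\in\mathrm{GL}_{d-1}(R_\fp)$. Put
\[
\sigma^g(\bc)=\tau^\ba_\fp(\det\Phi;g),
\]
and let $\sigma^g$ be zero on the unit ideal. By Lemma~\ref{lem:change}, this depends only on the equivalence class of $\bc$. It is unchanged if an entry of $\bc$ is multiplied by the square of a unit.

We claim that $\sigma^g$ is a symbol on $R_\fp$. Consider an instance of one of the four identities. Multiplying all its variables by the square of a common denominator, we may assume that they lie in $R$. Change them one at a time by elements of a high power of $\fp$, avoiding finitely many primes of height $\leq d-2$ at each step (Lemma~\ref{lem:avoid}). In this way we arrange that each sequence $\bc$ in the identity is a partial system of $R$. By the Chinese remainder theorem, there are $g_1,g_2\in R$ such that, in all the rings $Q(\bc)$ at once, $g_1/g_2^2$ is the unit equal to $g$ at $\fp$ and to $1$ elsewhere. For each of these sequences,
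\[
\sigma^g(\bc)=\sigma(\bc,g_1)-\sigma(\bc,g_2^2)=\sigma(\pm g_1,\bc)-\sigma(\pm g_2^2,\bc),
\]
where the sign is $(-1)^{d-1}$. So the identity for $\sigma^g$ follows from the same identity for $\sigma$.

Now choose a partial system $\ba$ generating $\fp R_\fp$. By Lemmas~\ref{lem:K1} and~\ref{lem:additive}, there is a homomorphism $\theta_\fp$ with $\theta_\fp([g]\deg_\fp\ba)=\tau_\fp^\ba(g)$ for all $g$. The symbols $\sigma^g$ and $\theta_\fp([g]\deg_\fp(-))$ on $R_\fp$ agree on regular systems. By induction they are equal, and \eqref{eq:theta} follows from Lemma~\ref{lem:additive}.

For the last claim, let $x\in\fp\setminus\fm^2$. Since $R/xR$ is regular, we can choose $\ba$ with first entry $x$. The symbol $\sigma(x,-)$ is zero by induction, hence so are $\tau^\ba$ and $\theta_\fp$.
\end{proof}

Assume now that $R$ is complete, and let $B$ be as in Proposition~\ref{prop:surface}. Let $\fs=\ker(R\to B)$. By condition (3) there, $B$ has fraction field $F=k(\fs)$. Call a curve $\fr\supset\fs$ \emph{simple} or \emph{double} according as $B\otimes k(\fr)$ has dimension $1$ or $2$. The double curves are those containing the conductor $\fc$ of $R/\fs\subset B$, so they are finite in number. If $\fr$ is simple, then $(R/\fs)_\fr=B_\fr$ is a discrete valuation ring. Call $f\in F^\times$ \emph{clean} if it is a unit of $B_\fr$ for every double curve $\fr$.

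The Cousin complex identifies the canonical module $\Ext^{d-2}_R(B,R)\simeq B$ with a submodule of $\omega_\fs$. Let $\lambda$ be a generator. For every curve $\fr\supset\fs$, the $R_\fr$-lattice $B_\fr$ is self-dual for the form $(x,y)\mapsto xy\lambda$. If $\fr$ is simple with uniformizer $\pi$, then the component $\lambda_\pi$ of $\delta(\lambda/\pi)$ at $\fr$ generates $\omega_\fr$. Using Morel's residue $\partial^\pi$ \cite[Theorem 3.15]{Morel}, put
\[
\partial_\fr(\zeta)=\partial^\pi(\zeta)\lambda_\pi\qquad(\zeta\in\KMW_*(F)).
\]
This is independent of $\pi$. In degree $1$ it is the residue of $\zeta\lambda$ defined in Section~\ref{sec:degree}. If $u$ is a unit at $\fr$, then $\partial_\fr(\zeta[u])=[u]\partial_\fr(\zeta)$ for $\zeta$ of degree $1$. Define
\[
\rho\colon\KMW_2(F)\to M,\qquad\rho(\zeta)=\sum_{\fr\text{ simple}}\theta_\fr(\partial_\fr\zeta).
\]
The next two lemmas are reciprocity laws for $\rho$.

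\begin{lem}\label{lem:rec1}
Let $g\in R/\fs$ and $f\in F^\times$ be clean, and suppose that $f$ is a unit at every curve containing $\fs$ and $g$. Then $\rho([f][g])=0$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the finite set of curves containing $\fs$ and $g$. They are simple, so $\fs$ is generated by $d-2$ elements in the semilocalization of $R$ at $\Sigma\cup\{\fs\}$. Changing these generators by elements of $\fs^2$, we may assume that they form a regular sequence $\bb$ in $R$. Write $\lambda=w\{1/\bb\}$ with $w\in F^\times$. For $\fr\in\Sigma$, the lattice $B_\fr=R_\fr/(\bb)$ is self-dual for both $\lambda$ and $\{1/\bb\}$, so $w$ is a unit at $\fr$.

Semilocalize $R/(\bb)$ at $\Sigma$ and at its minimal primes. The result is the product of a semilocalization of $R/\fs$ and an artinian ring. Write the units $(wf,1)$ and $(w,1)$ of this ring as $f_1/h^2$ and $f_2/h^2$ with $f_1,f_2,h\in R$. Then $[f_1]-[f_2]$ equals $\qf w[f]$ at $\fs$, and $f_1=f_2$ at the other minimal primes of $(\bb)$. Lift $g$ to an element of $R$ outside all minimal primes of $(\bb)$ and of $(\bb,f_1f_2)$. This is possible, since $g$ is already nonzero at those that contain $\fs$. We have
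\[
\sigma(\bb,f_1,g)-\sigma(\bb,f_2,g)=\sigma(\bb,-g,f_1)-\sigma(\bb,-g,f_2).
\]
We expand both sides by \eqref{eq:theta}.

On the left, a curve $\fr$ not containing $g$ contributes $\theta_\fr\big([g](\deg_\fr(\bb,f_1)-\deg_\fr(\bb,f_2))\big)$. By Lemma~\ref{lem:degree} for $R_\fr$, the difference of degrees is zero if $\fr\not\supset\fs$, and is the residue of $[f]\lambda$ otherwise. If $\fr$ is double, this residue vanishes: $f$ has order zero, and $B_\fr$ is self-dual for both $\lambda$ and $f\lambda$. So the left side is the sum of the $\theta_\fr(\partial_\fr([f][g]))$ over the simple curves outside $\Sigma$.

On the right, a curve $\fr$ containing $(\bb,g)$ contributes $\theta_\fr\big(([f_1]-[f_2])\deg_\fr(\bb,-g)\big)$. If $\fr\not\supset\fs$, then $f_1\equiv f_2$ modulo $\fr$ and this is zero. If $\fr\in\Sigma$, it equals
\[
\theta_\fr\big(\qf{-1}[f]\,\partial_\fr[g]\big)=-\theta_\fr\big(\partial_\fr([f][g])\big).
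\]
The equality of the two sides therefore says that $\rho([f][g])=0$.
\end{proof}

Since $\qf w[f]=[wf]-[w]$ and $[g][f]=\epsilon[f][g]$, the lemma also gives
\begin{equation}\label{eq:rec}
\rho(\qf w[f][g])=\rho(\qf w[g][f])=0
\end{equation}
whenever $w$ satisfies the same hypotheses as $f$. We next allow both entries to lie in $B$. The argument follows the treatment of symbols in quadratic extensions by Bass and Tate \cite{BT}, and it is the reason for excluding triple curves in Proposition~\ref{prop:surface}.

\begin{lem}\label{lem:rec2}
Let $f,g\in B$ be clean and without common prime factor. Suppose that any two of $1,f,g$ form a basis of $B\otimes k(\fr)$ for every double curve $\fr$. Then $\rho(\qf w[f][g])=0$ for all $w\in B^\times$.
\end{lem}

\begin{proof}
By Nakayama's lemma, $f$ and $g$ generate $B$ over the semilocalization of $R/\fs$ at the double curves. When $1$ is expressed in these generators, the coefficients are units. Clearing denominators gives
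\[
c=af+bg,\qquad a,b,c\in R/\fs,
\]
with $a,b,c$ in no double curve. We may change $a$ and $b$ by elements of $\fc$, since this changes $c$ by an element of $\fc$. No simple curve contains $\fc$. So we can arrange that $a,b,c$ are nonzero, that $a$ is prime to $fg$ in $B$, and that $b$ is prime to $afg$. Then $c$ is prime to $abfg$.

Put $y=-bg/(af)$, so that $bg=y\cdot(-af)$ and $c=af\cdot(1-y)$. The relations $[af][-af]=0$ and $[1-y][y]=0$ give $[af][bg]=[af][y]=[c][y]$. Expanding the left side, we find
\[
[f][g]=[c][y]-\qf f[a][g]-\qf g[af][b].
\]
After multiplication by $\qf w$, each term on the right is killed by $\rho$, by \eqref{eq:rec} applied to $c$, $a$ and $b$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We may assume that $R$ is complete of dimension $d\geq3$. Let $\sigma$ vanish on regular systems. By \eqref{eq:theta}, it suffices to show that $\theta_\fp=0$ for every curve $\fp$. Choose $B$ and $s$ for $\fp$ as in Proposition~\ref{prop:surface}.

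A clean element $t\in\fm_B\setminus\fm_B^2$ generates a prime lying over a simple curve $\fr$. Write $\theta_t(\xi)=\theta_\fr(\xi\lambda_t)$ for $\xi\in\KMW_1(k(\fr))$. The element $s$ is clean, and we must show that $\theta_s=0$. Below, the basis hypothesis of Lemma~\ref{lem:rec2} is achieved by adding an element of $t\fm B$, where $t$ is clean. Lemma~\ref{lem:avoid} allows this, because $tB$ spans $B\otimes k(\fr)$ for each double curve $\fr$.

We first show that $\theta_t[u]=0$ for all units $u$ of $B/tB$. Since $\qf w[u]=[wu]-[w]$, this assertion is unchanged if $t$ is multiplied by a unit. Multiply $t$ by a suitable element of $1+\fm B$, and then choose a suitable lift $g\in B^\times$ of $u$. Lemma~\ref{lem:rec2} then gives $\theta_t[u]=\rho([t][g])=0$.

Let $\pi$ be any uniformizer of $B/tB$. We have $[u\pi^n]=[u]+\qf u[\pi^n]$, and $[\pi^n]$ is an integral combination of $[\pi]$ and $\qf{-1}[\pi]$. Hence $\theta_t=0$ as soon as $\theta_t(\qf w[\pi])=0$ for all $w\in B^\times$.

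Now let $t,t'$ be clean generators of $\fm_B$. After multiplying them by suitable units, Lemma~\ref{lem:rec2} gives
\[
0=\rho(\qf w[t][t'])=\theta_t(\qf w[t'])+\theta_{t'}(\epsilon\qf w[t])\qquad(w\in B^\times).
\]
So $\theta_{t'}=0$ implies $\theta_t=0$.

Finally, choose $x\in\fm$ with $x\notin\fm_B^2$. After changing it by an element of $\fm^2$, it is clean. By Proposition~\ref{prop:theta}, $\theta_x=0$. The plane $\fm_B/\fm_B^2$ contains at least three lines, so there is $t$ with $(t,x)=(t,s)=\fm_B$. After changing it by an element of $\fm_B^2$, it too is clean. We conclude that $\theta_t=0$, and then that $\theta_s=0$.
\end{proof}

\begin{cor}\label{cor:local}
Every symbol $\sigma$ on a regular local ring $(R,\fm)$ is of the form $j\circ\deg$ for a unique homomorphism $j\colon\GW(\fm)\to M$.
\end{cor}

\begin{proof}
Fix a regular system $(\ba,x)$. Every regular system is equivalent to $(\ba,ux)$ for a unit $u$, and $\sigma(\ba,ux)$ depends only on the residue class of $u$. As a function of this class it satisfies \eqref{eq:GW}. The first relation follows from (S1), the second from (S2) and $\sigma(\ba,u^2x^2)=\sigma(\ba,x^2)$, and the third from (S1) and (S3) with $g=ux$ and $h=vx$. So there is a unique $j$ such that $\sigma$ and $j\circ\deg$ agree on regular systems. Apply Theorem~\ref{thm:local} to their difference.
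\end{proof}

\section{Proofs of the comparison and splitting theorems}\label{sec:proofs}

Let $A$ be a regular noetherian domain of dimension $d\geq3$. By a \emph{point} we mean a maximal ideal of height $d$. Fix a generator of $L_y$ at each point $y$. Equivalence classes of systems of $A_y$ generating proper ideals are then the same as oriented $y$-primary ideals, and we let $\sigma_y$ send a system to its class in $E(A,L)$. In a global sequence $\bc$, the first entry lies in $L^{-1}$ and the others lie in $A$. If its ideal has height $\geq d$, then
\begin{equation}\label{eq:global}
\sum_y\sigma_y(\bc)=0.
\end{equation}

By prime avoidance, sequences at finitely many points can be approximated to any order by a global sequence whose first $i$ entries generate an ideal of height $\geq i$ for every $i$. In particular, every oriented ideal $X$ has a \emph{complement}: an oriented ideal $Z$ with disjoint support such that $X\sqcup Z$ is global. Here we allow the unit ideal, and regard it as global. The support of $Z$ can be chosen to miss any given finite set.

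\begin{prop}\label{prop:global}
For every point $y$, the function $\sigma_y$ is a symbol on $A_y$.
\end{prop}

\begin{proof}
We first show, as in \cite[\S5]{BS00}, that multiplying an orientation by the square of a unit $u$ does not change its class. Let $(\bb,f,g)$ be a global sequence with ideal $J$ of height $d$ that represents the given system at $y$. We may assume that $u\in A$ and that $u\equiv1$ modulo the other primary components of $J$. Over $A/(\bb)$, the unimodular row $(u^2,f,g)$ is the first row of a matrix in $\mathrm{SL}_3$ \cite{ST}. Let $N$ be its lower right $2\times2$ block. The first row of the inverse matrix is $(\det N,-f',-g')$, where $(f',g')=(f,g)\operatorname{adj}(N)$. A matrix is block triangular if and only if its inverse is, so $(\bb,f',g')$ also generates $J$. The two orientations differ by $\det N\equiv u^{-2}$. Comparing their relations \eqref{eq:global} proves the claim.

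To prove (S1)--(S3), we approximate $\ba$ by a global sequence of height $\geq d-1$, and we may assume that it vanishes at $y$. Let $C$ be the ring obtained from $A/(\ba)$ by discarding its artinian direct factors. A nonzerodivisor $g\in C$, extended by $1$ on these factors, gives a relation \eqref{eq:global} for $(\ba,g)$. The minimal primes of $C$ are nonmaximal, so Lemma~\ref{lem:avoid} applies to them. We omit $\ba$ from the notation.

For (S2), approximate $h$ by a nonzerodivisor of $C$. Choose $v\in C$ vanishing to high order at $y$, invertible at the other zeros of $h$, and such that $h'=h+v^2$ is a nonzerodivisor. At a zero $z\neq y$ of $h$ we have $h'\equiv v^2$ modulo $h$. At a zero $z\neq y$ of $h'$ we have $h\equiv-v^2$ modulo $h'$. In both cases $v$ is a unit at $z$. So
\[
\sigma_z(hh')=\sigma_z(h)+\sigma_z(-h')
\]
for all $z\neq y$. By \eqref{eq:global} this also holds at $y$, where it is (S2).

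Thus (S2) holds at every point. For a unit $u$ at a point $z$, we deduce
\begin{equation}\label{eq:hyp}
\sigma_z(uh^2)=\sigma_z(uh)+\sigma_z(-uh)=\sigma_z(u^2h^2)=\sigma_z(h^2).
\end{equation}
For the first equality, move $u$ to an entry of $\ba$ before applying (S2).

For (S1) and (S3), approximate $g$ and $h$ by elements of $C$ with no common zero other than $y$, and such that $g$, $h$ and $e=g+h$ are nonzerodivisors. By \eqref{eq:global}, it suffices to check the identities at the points $z\neq y$. There, (S1) follows from invariance under squares if $h$ is a unit, and from \eqref{eq:hyp} if $g$ is a unit. For (S3), at most one of $g,h,e$ vanishes at $z$. If $g$ does, use $he\equiv h^2$ modulo $g$, and similarly for $h$. If $e$ does, use $gh\equiv-g^2$ modulo $e$, together with (S2).

For (S4), approximate $\bb,f,f',g$ globally, so that $\bb$ and any two of $f,f',g$ generate an ideal of height $\geq d$, and so that $y$ is the only possible common zero of all of them. At a zero $z\neq y$ of $\bb$, one of $f,f',g$ is a unit. If it is $f$ or $f'$, then (S4) at $z$ reduces to an equality between two equivalent systems. If it is $g$, then (S4) reads
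\[
\sigma_z(\bb,f,f')+\sigma_z(\bb,f,-f')=\sigma_z(\bb,f,gf')+\sigma_z(\bb,f,-gf'),
\]
which follows from \eqref{eq:hyp}. Again \eqref{eq:global} gives the identity at $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:global} and Corollary~\ref{cor:local}, there is a homomorphism
\[
j\colon\bigoplus_y\GW(y,L)\to E(A,L)
\]
with $j\circ\deg_y=\sigma_y$ for every $y$. Local degrees generate the source, so it remains to show that $j$ kills boundaries.

Let $\fp$ have height $d-1$. Choose a global sequence $\ba$ of height $d-1$ generating $\fp A_\fp$. The group $\KMW_1(\fp,L)$ is generated by the elements $[f]\deg_\fp(\ba)$ with $f\in k(\fp)^\times$. In the total ring of fractions of $A/(\ba)$, consider the unit equal to $f$ at $\fp$ and to $1$ elsewhere. Write it as $g/h^2$ with $g,h\in A$. By Lemma~\ref{lem:degree},
\[
\partial\big([f]\deg_\fp(\ba)\big)=\sum_y\deg_y(\ba,g)-\sum_y\deg_y(\ba,h^2).
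\]
By \eqref{eq:global}, $j$ kills both sums.
\end{proof}

To pass to Theorem~\ref{thm:split}, we use the addition and subtraction principles of \cite[Theorems 3.2 and 3.3]{BS00}, which hold for every noetherian ring of dimension $d\geq2$. They have the following consequences.
\begin{enumerate}
\item[(a)] If $X$ and $Y$ are oriented ideals with disjoint supports, and two of $X$, $Y$, $X\sqcup Y$ are global, then so is the third.
\item[(b)] Let $P$ be projective of rank $d$ with determinant $L$, and let $P\to J$ be a surjection onto an ideal of height $d$. If the induced orientation of $J$ is global, then $P$ has a free direct summand of rank one.
\end{enumerate}
The next lemma is \cite[Theorem 4.2]{BS00}. That part of \cite{BS00} assumes that $A$ contains $\mathbf Q$, so we recall why the assumption is not needed.

\begin{lem}\label{lem:zero}
An oriented ideal whose class in $E(A,L)$ is zero is global.
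\end{lem}

\begin{proof}
Write $X\sim Y$ if $X$ and $Y$ have a common complement $Z$. We claim that every complement $Z'$ of $X$ disjoint from $Y$ is then a complement of $Y$. Passing through a third complement, we may assume that $Z'$ is disjoint from $Z$. Choose a complement $W$ of $Z$ disjoint from $X$, $Y$ and $Z'$. By (a), $X\sqcup Z'\sqcup W\sqcup Z$ is global. Hence so are $W\sqcup Z'$, then $Y\sqcup Z\sqcup W\sqcup Z'$, and finally $Y\sqcup Z'$.

It follows that $\sim$ is an equivalence relation compatible with disjoint union. Each class has representatives missing any given finite set. The classes therefore form an abelian group, whose zero element consists of the global oriented ideals. This group receives a homomorphism from $E(A,L)$ that sends each oriented ideal to its class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Part (2) follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:zero}. One implication in (1) is contained in Proposition~\ref{prop:euler}. Conversely, suppose that $e(P)=0$ and choose $\alpha\colon P\to A$ whose image $J$ has height $\geq d$. If $J=A$, we are done. Otherwise the induced orientation of $J$ has degree $e(P)$. It is global by (2), and we conclude by (b).
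\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
The degrees of two orientations of one primary ideal differ by an element of rank zero. Conversely, the differences of orientations of $y$ itself generate the elements of rank zero in $\GW(y)$. So Theorem~\ref{thm:main} induces an isomorphism $E_0(A)\simeq\CH^d(A)$.

Let $A$ be smooth over a finite field. Applying the Bertini theorem with Taylor conditions \cite[Theorem 1.2]{Poonen} $d$ times, we see that every reduced oriented ideal has a reduced complement missing any given finite set. Let $G$ be the free abelian group on the oriented points, and let $G'\subset G$ be generated by the reduced globally oriented ideals. By taking complements once or twice, we can replace any element of $G$, modulo $G'$, by a sum of oriented points with distinct supports. Lemma~\ref{lem:zero} then shows that $G/G'\to E(A,A)$ is injective, and Theorem~\ref{thm:main} shows that it is surjective. Identifying the orientations of each point gives the stated presentation of $\CH^d(A)$.
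\end{proof}

\section{Forgetting orientations over the integers}

The image of $e(P)$ in $\CH^d(A)$ is the cycle of zeros of a section of $P^\vee$, which is $(-1)^dc_d(P)$. Corollary~\ref{cor:arith} therefore follows from Theorem~\ref{thm:split} and the next proposition.

\begin{prop}
Let $A$ be a regular domain of dimension $d\geq1$, finitely generated over $\Z$. Then $\CW^d(A,L)\to\CH^d(A)$ is an isomorphism for every $L$.
\end{prop}

\begin{proof}
The kernel is generated by the elements of rank zero in the groups $\GW(y,L)$. The field $k(y)$ is finite. So these elements vanish if $k(y)$ has characteristic $2$, and they form a group of order $2$ otherwise.

Let $y$ have odd residue characteristic. Choose $\fp\subset y$ of height $d-1$ such that $A/\fp$ is regular at $y$. Then $F=k(\fp)$ is a global field. If it is a number field, let $v$ be a place above $2$. Otherwise, let $v$ be a place with no center on $A/\fp$. Let $q\in I(F)^2$ be the Witt class of the norm form of the quaternion algebra ramified exactly at $y$ and $v$. By Lemma~\ref{lem:K1}, the pair $(1,q)$ and a nonzero $\mu\in\omega_\fp\otimes L$ define an element $\xi\in\KMW_1(\fp,L)$. All its residues have rank zero.

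At $y$, the second residue of any scalar multiple of $q$ is the anisotropic plane, so the residue of $\xi$ is nonzero. Let $z\neq y$ be a closed point of $A/\fp$ of odd residue characteristic, and let $O$ be the normalization of $(A/\fp)_z$. The dual of the lattice $O$ with respect to $\mu$ is a fractional ideal $cO$. The norm form is hyperbolic over the completions at all primes of $O$, so its multiple by $c^{-1}$ has a unimodular $O$-lattice. This lattice is self-dual in the sense of Section~\ref{sec:degree}, and the residue of $\xi$ at $z$ is zero. Thus $\partial\xi$ is the nonzero element of rank zero in $\GW(y,L)$.
\end{proof}

\begin{rem}
The conclusions of Corollary~\ref{cor:arith} also hold for every regular noetherian domain of dimension $d\geq3$ in which the residue fields at the points of height $d$ are quadratically closed, since then $\GW(y,L)=\Z$.
\end{rem}

\begin{thebibliography}{QSS79}

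\bibitem[Aso22]{Asok} A. Asok, \emph{Affine representability of quadrics revisited}, J. Algebra \textbf{608} (2022); arXiv:2104.08208.

\bibitem[AF22]{AF} A. Asok and J. Fasel, \emph{Euler class groups and motivic stable cohomotopy}, with an appendix by M. K. Das, J. Eur. Math. Soc. \textbf{24} (2022); arXiv:1601.05723.

\bibitem[BM00]{BM} J. Barge and F. Morel, \emph{Groupe de Chow des cycles orient\'es et classe d'Euler des fibr\'es vectoriels}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000), 287--290.

\bibitem[BT73]{BT} H. Bass and J. Tate, \emph{The Milnor ring of a global field}, in: Algebraic $K$-theory II, Lecture Notes in Math. \textbf{342}, Springer, 1973, 349--446.

\bibitem[BS99]{BS99} S. M. Bhatwadekar and R. Sridharan, \emph{Zero cycles and the Euler class groups of smooth real affine varieties}, Invent. Math. \textbf{136} (1999), 287--322.

\bibitem[BS00]{BS00} S. M. Bhatwadekar and R. Sridharan, \emph{The Euler class group of a Noetherian ring}, Compositio Math. \textbf{122} (2000), 183--222.

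\bibitem[Das19]{Das} M. K. Das, \emph{Remarks on Euler class groups and two conjectures}, arXiv:1901.10686.

\bibitem[Fas08]{Fasel} J. Fasel, \emph{Groupes de Chow--Witt}, M\'em. Soc. Math. Fr. \textbf{113} (2008).

\bibitem[FS09]{FS} J. Fasel and V. Srinivas, \emph{Chow--Witt groups and Grothendieck--Witt groups of regular schemes}, Adv. Math. \textbf{221} (2009), 302--329.

\bibitem[Kat86]{Kato} K. Kato, \emph{Milnor $K$-theory and the Chow group of zero cycles}, Contemp. Math. \textbf{55}, Part I, Amer. Math. Soc., 1986, 241--253.

\bibitem[MH73]{MH} J. Milnor and D. Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem[Mor12]{Morel} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. \textbf{2052}, Springer, 2012.

\bibitem[Mur94]{Murthy} M. P. Murthy, \emph{Zero cycles and projective modules}, Ann. of Math. \textbf{140} (1994), 405--434.

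\bibitem[Poo04]{Poonen} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004), 1099--1127.

\bibitem[QSS79]{QSS} H.-G. Quebbemann, W. Scharlau and M. Schulte, \emph{Quadratic and Hermitian forms in additive and abelian categories}, J. Algebra \textbf{59} (1979), 264--289.

\bibitem[Sch17]{Schlichting} M. Schlichting, \emph{Euler class groups and the homology of elementary and general linear groups}, Adv. Math. \textbf{320} (2017), 1--81.

\bibitem[ST75]{ST} R. G. Swan and J. Towber, \emph{A class of projective modules which are nearly free}, J. Algebra \textbf{36} (1975), 427--434.

\bibitem[vdK89]{vdK} W. van der Kallen, \emph{A module structure on certain orbit sets of unimodular rows}, J. Pure Appl. Algebra \textbf{57} (1989), 281--316.

\end{thebibliography}

\end{document}
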